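\documentclass[a4paper,leqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\newcounter{NNN}[section]
\renewcommand{\theNNN}{\thesection.\arabic{NNN}}
\newcommand{\nn}{\par\medskip\refstepcounter{NNN}\noindent{\bf\theNNN.\ }}
\numberwithin{equation}{NNN}
\newcommand{\pf}{\par\medskip\noindent{\bf Proof. }}
\newcommand{\qd}{\hfill$\Box$\par\medskip}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\medskip}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\End}{\operatorname{End}}

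\begin{document}
\title{On a $p$-adic Green function for signature (2,2)\\ and the averaged Colmez formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kudla's program relates arithmetic intersection numbers to derivatives of Eisenstein series and $L$-series. One of its main achievements is the averaged Colmez formula. It expresses $L'(0,\eta)/L(0,\eta)$, for the quadratic character $\eta$ of a CM field, through complex periods of abelian varieties.

This text proves the $p$-adic counterpart, up to logarithms of algebraic numbers, for every CM field and every prime $p$ at which the $p$-adic $L$-function has no trivial zero. The periods are now crystalline. For imaginary quadratic fields one recovers the $p$-adic Chowla--Selberg formula of Ogus. The proof compares a $p$-adic Green function for Hecke correspondences on Shimura curves with a modular generating series built from derivatives of Eisenstein series. The facts on Hilbert modular forms that we need are collected in an appendix.
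\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Kudla \cite{Ku} predicts that special cycles with suitable Green functions form modular generating series, and that their heights are governed by derivatives of Eisenstein series. Berndt and K\"uhn \cite{BK} proved the modularity statement for Hecke correspondences on the compactified square of the modular curve. Much of the interest of such statements lies in what they say about periods. Let $E$ be a CM field of degree $2d$, with totally real subfield $F$ and quadratic character $\eta$. The averaged form of Colmez's conjecture \cite{Co}, proved in \cite{AGHM} and \cite{YZ}, implies
$$
2^{-d}\sum_\Phi\log\Big|\frac1{\pi^{d}}\int_{A_\Phi(\C)}\alpha\wedge\bar\alpha\,\Big|\ \equiv\ \frac{L'(0,\eta)}{L(0,\eta)}
$$
modulo logarithms of algebraic numbers. Here $\Phi$ runs over the CM types of $E$, $A_\Phi$ is an abelian variety over $\Qb$ of type $\Phi$, and $\alpha$ is a non-zero algebraic $d$-form on it.

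Now let $p$ be a prime and let $L_p(s)=L_p(s,\eta\omega)$ be the $p$-adic $L$-function of Deligne and Ribet. If a prime of $F$ above $p$ splits in $E$, then $L_p(0)=0$ and the leading term is given by the Gross--Stark formula \cite{DDP}, \cite{DKV}. In the remaining case $L_p(0)\ne0$, and one expects $L_p'(0)$ to be a logarithm of $p$-adic periods. Ogus \cite{Og2} proved this for $F=\Q$, and Coleman \cite{Cl} computed the relevant Frobenius matrices for the Fermat curves. For general $F$, relations of this kind have been conjectured by Kashio and Yoshida \cite{KY}, \cite{Ka}. We know of no earlier proof in the non-split case for fields beyond the reach of the Fermat curves.

If no prime above $p$ splits, the reduction of $A_\Phi$ is supersingular. It then has a quasi-isogeny $J$ to itself which induces complex conjugation on $E$. This $J$ acts on de Rham cohomology with coefficients in $\C_p$, and it takes the place of complex conjugation in the period integral. We fix embeddings of $\Qb$ into $\C$ and $\C_p$. From now on $\log$ is the $p$-adic logarithm with $\log p=0$, and $\equiv$ means congruence modulo the $\Q$-vector space $\LL=\log\Qb^\times$.

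\medskip\noindent{\bf Main Theorem.} \emph{Let $E/F$ be any CM extension and $p$ any prime such that no prime of $F$ above $p$ splits in $E$. Then}
$$
2^{-d}\sum_\Phi\log\int_{A_\Phi}\alpha\wedge J^*\alpha\ \equiv\ \frac{L_p'(0)}{L_p(0)} .
$$

Together with the Gross--Stark formula, this determines $L_p'(0)$ modulo $\LL$ for all $E$ and $p$. Two limitations should be stated. We do not identify the algebraic number hidden in the sign $\equiv$. And, as in \cite{AGHM} and \cite{YZ}, we treat the average over all CM types and not each Galois orbit of types.

\head{Overview of the results and plan of the text}

In section 1 we define the periods. Besides the integral above, there are periods $Q(\Phi,\Phi',\sigma)$ coming from a quasi-isogeny between the reductions of $A_\Phi$ and $A_{\Phi'}$.

In section 2 we fix an embedding $\tau$ of $F$ and consider a Shimura curve uniformized by Drinfeld's upper half plane. At a CM point we compare an algebraic local parameter $t$ with the uniformizing coordinate $w$, and put $\lambda_\tau=dt/dw$.

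\medskip\noindent{\bf Theorem A.} \emph{Suppose that $\Phi$ and $\Phi'$ differ exactly above $\tau$, and let $\rho\in\Phi$ lie above $\tau$. Then $\lambda_\tau\,Q(\Phi,\Phi',\rho)$ is algebraic.}

\medskip
Section 3 deals with the Green function. For an element $\gamma$ of a definite quaternion algebra, a cross ratio $R(\gamma)$ plays the role of the function $R(z,M)$ in \cite{BK}. We sum $\log\tau R(\gamma)$ over the elements of given norm in a lattice $M$, leaving out the $e(M,n)$ singular terms, and call the result $G(M,n)$. We let $n$ run through the powers of an auxiliary prime element $\varpi$. A sequence is called \emph{negligible} if it satisfies a rational linear recurrence which has $1$ at most as a simple root.

\medskip\noindent{\bf Theorem B.} \emph{For suitable $\varpi$, the sequence $G(M,n_0\varpi^m)-2e(M,n_0\varpi^m)\log\lambda_\tau$ is negligible in $\C_p/\LL$.}

\medskip
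In section 4 we multiply two $p$-adic families of Eisenstein series of weight one and differentiate. The resulting coefficients $C'(n)$ contain the same sums of logarithms, with $L_p'(0)$ in place of the singular terms.

\medskip\noindent{\bf Theorem C.} \emph{The generating series $\sum_nC'(n)q^n$ is a classical Hilbert modular form of parallel weight $2$ with coefficients in $\C_p$.}

\medskip
Section 5 compares the two series and proves the Main Theorem. No intersection multiplicities have to be computed, since all contributions of the places away from $p$ lie in $\LL$.

Several ideas come from earlier work. The reduction to pairs of nearby CM types, and the way a series of weight one is played off against a form of weight two, are those of Yuan and Zhang \cite{YZ}. Lowering the level of a product of modular forms by $U_p$ goes back to Hida \cite{Hi}. Derivatives of $p$-adic families of weight one were related to rigid analytic functions by Darmon, Pozzi and Vonk \cite{DPV}. Giampietro and Darmon \cite{GD} and Daas \cite{Da} studied $p$-adic theta functions at CM points of two \emph{different} fields, where the values are algebraic. Periods defined through supersingular reduction are due to Andr\'e \cite{An}, and periods of CM points on Drinfeld's half plane occur in Franc's thesis \cite{Fr}.

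\section{CM abelian varieties and their $p$-adic periods}

Throughout, $S$ is the set of primes of $F$ above $p$ and $r=|S|$. No prime in $S$ splits in $E$. We write $N$ for the norm from $E$ to $F$, and $x\sim y$ if $x/y\in\Qb^\times$.

An abelian variety $A$ over $\Qb$ of dimension $d$, with $E\subset\End^0(A)$, has \emph{type} $\Phi$ if $E$ acts on $H^0(A,\Omega^1)$ through the embeddings in $\Phi$. The type determines $A$ up to $E$-linear isogeny. It has good reduction $\bar A$ over $\overline{\mathbb F}_p$. By Berthelot and Ogus \cite{BO}, $H^*_{dR}(A)\otimes\C_p$ is functorial for quasi-isogenies of $\bar A$.

\nn{\bf Lemma.}\label{lem:J} \emph{The commutant of $E$ in $\End^0(\bar A)$ is $E$. There is an invertible $J\in\End^0(\bar A)$ with $JxJ^{-1}=\bar x$ for all $x\in E$. If $A'$ has type $\Phi'$, there is an $E$-linear quasi-isogeny $f:\bar A\to\bar A'$.}

\pf Every prime of $E$ above $p$ is stable under conjugation. By the Shimura--Taniyama formula all slopes of $\bar A$ are therefore $1/2$. So $\bar A$ and $\bar A'$ are isogenous to the $d$-th power of a supersingular elliptic curve, and $\End^0(\bar A)$ is central simple of dimension $4d^2$ over $\Q$. Thus $E$ is a maximal subfield, and $J$ and $f$ exist by the Skolem--Noether theorem.\qd

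\nn{\bf Definition.} For $\sigma:E\to\Qb$ let $\omega_\sigma$ and $\omega'_\sigma$ span the $\sigma$-eigenlines of $H^1_{dR}(A/\Qb)$ and $H^1_{dR}(A'/\Qb)$. We define
$$
J^*\omega_\sigma=P(\Phi,\sigma)\,\omega_{\bar\sigma},\qquad f^*\omega'_\sigma=Q(\Phi,\Phi',\sigma)\,\omega_\sigma,\qquad P(\Phi)=\int_A\alpha\wedge J^*\alpha ,
$$
where $\int_A$ is the trace on $H^{2d}_{dR}(A)$. As $J$ and $f$ are unique up to $E^\times$, these numbers are well defined in $\C_p^\times/\Qb^\times$.

\nn{\bf Lemma.}\label{lem:PQ} \emph{One has $P(\Phi)\sim\prod_{\sigma\in\Phi}P(\Phi,\sigma)$ and}
$$
P(\Phi,\sigma)\,P(\Phi',\bar\sigma)\sim Q(\Phi,\Phi',\sigma)^{-1}\,Q(\Phi',\Phi,\bar\sigma)^{-1}.
$$

\pf The first claim follows by taking $\alpha=\bigwedge_{\sigma\in\Phi}\omega_\sigma$. For the second take $J'=fJf^{-1}$. Applying $f^*J'^*=J^*f^*$ to $\omega'_\sigma$ gives
$$
P(\Phi',\sigma)\,Q(\Phi,\Phi',\bar\sigma)=Q(\Phi,\Phi',\sigma)\,P(\Phi,\sigma).
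$$
Since $J'^2\in E$, we have $P(\Phi',\sigma)P(\Phi',\bar\sigma)\sim1$. Using $f^{-1}$, we have $Q(\Phi',\Phi,\bar\sigma)\sim Q(\Phi,\Phi',\bar\sigma)^{-1}$.\qd

\section{Shimura curves and the period of a CM point}

In this section and the next we fix $\tau:F\to\Qb$ and an extension $\sigma$ of $\tau$ to $E$. Let $\p\in S$ be the prime induced by $\tau$. Let
$$
B=E\oplus Ej,\qquad jx=\bar xj,\qquad j^2\in F^\times,
$$
be a totally definite quaternion algebra which is split at $\p$. The element $\gamma=x+yj\in B^\times$ acts on $\mathbb P^1(\C_p)$ by
$$
\gamma(w)=\frac{\sigma(x)\,w+\tau(j^2)\,\sigma(y)}{\sigma(\bar y)\,w+\sigma(\bar x)} .
$$
After a change of coordinate this is the usual action of $B_\p^\times\cong\mathrm{GL}_2(F_\p)$. The complement of $\mathbb P^1(F_\p)$, taken in that other coordinate, is Drinfeld's half plane $\HH_\p$. It contains the fixed points $w=0$ and $w=\infty$ of $E^\times$, because $E_\p$ is a field.

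Let $K=\prod_{v\neq\p}K_v$ be a compact open subgroup of the finite id\`eles of $B$ away from $\p$, and let $\Gamma$ be the group of elements of $B$ of norm one which lie in $K$. Let $\tilde B$ be the quaternion algebra obtained from $B$ by changing the invariants at $\tau$ and $\p$. We use the following form of $p$-adic uniformization.

\nn{\bf Theorem.} (\v Cerednik \cite{Ce}; see also \cite{Va}) \emph{If $K$ is small enough, $\Gamma$ is a Schottky group and $X=\Gamma\backslash\HH_\p$ is a smooth projective curve of genus at least two. It has a model over $\Qb$, and $X(\C)=\Delta\backslash\HH$ for a torsion free arithmetic Fuchsian group $\Delta$ attached to $\tilde B$.}

\medskip
We always take $K$ that small. Finite \'etale covers of $X$ are defined over $\Qb$, and so are non-constant morphisms between curves over $\Qb$ of genus at least two. Hence every $h\in B^\times$ gives an \'etale correspondence of $X$ over $\Qb$. It consists of the two maps
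$$
(\Gamma\cap h^{-1}\Gamma h)\backslash\HH_\p\longrightarrow X,\qquad w\mapsto w,\quad w\mapsto h(w).
$$
Fix $x_0\in E^\times$ such that $u=\sigma(x_0/\bar x_0)$ is not a root of unity.

\nn{\bf Lemma.}\label{lem:CM} \emph{Let $g\in B^\times$, and let $P\in X$ be the image of $g(0)$.}

(i) \emph{The point $P$ is algebraic. The automorphism $\varphi$ of the formal neighbourhood of $P$ induced by $gx_0g^{-1}$ is defined over $\Qb$ and has derivative $u$.}

(ii) \emph{Let $\zeta\in\HH$ lie above $P$. Over $\C$, the germ $\varphi$ is induced by an element $\delta\in\tilde B^\times$ fixing $\zeta$, and $F(\delta)\cong E$.}

\pf Take $h=gx_0g^{-1}$. The two maps above agree at the image of $g(0)$, and their derivatives there differ by the factor $u\ne1$. So this point is isolated in their equalizer, which is defined over $\Qb$. This gives (i).

Over $\C$ both maps are coverings of hyperbolic surfaces. Thus $\varphi$ lifts to an element $\delta\in\mathrm{PSL}_2(\mathbb R)$ which fixes $\zeta$ and commensurates $\Delta$. The commensurator of $\Delta$ comes from $\tilde B^\times$ (see \cite{Bo}). The reduced trace of $\delta/\bar\delta$ is mapped by $\tau$ to $u+u^{-1}$. Hence $\delta/\bar\delta$ and $x_0/\bar x_0$ have the same minimal polynomial over $F$.\qd

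\nn{\bf Definition.}\label{def:lambda} Let $t$ be a local parameter, defined over $\Qb$, at the image of $0$ in $X$. We put
$$
\lambda_\tau=\frac{dt}{dw}(0)\in\C_p^\times/\Qb^\times .
$$
This does not depend on $t$ or $K$. The element $j$ acts by $w\mapsto\tau(j^2)/w$ and gives a correspondence over $\Qb$. So an algebraic local parameter at the image of $\infty$ has an expansion $\lambda'w^{-1}+\dots$ with $\lambda'\sim\lambda_\tau$.

\nn{\bf Theorem A.}\label{thm:A} \emph{Suppose that $\Phi$ and $\Phi'$ differ exactly above $\tau$, and let $\rho\in\Phi$ lie above $\tau$. Then $\lambda_\tau\sim Q(\Phi,\Phi',\rho)^{-1}$. In particular $\lambda_\tau$ does not depend on $B$.}

\pf {\bf 1.} Take $P,\varphi,\zeta,\delta$ as in Lemma \ref{lem:CM} with $g=1$, and identify $F(\delta)$ with $E$. View $V=\tilde B$ as a right $E$-vector space. The reduced norm is a hermitian form on $V$, of signature $(1,1)$ at $\tau$ and definite at the other real places. Left multiplication identifies the norm one group of $\tilde B$ with $\mathrm{SU}(V)$.

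Shimura's construction \cite{Sh1} (see also \cite[\S3]{YZ}) gives a finite \'etale cover $X_1$ of $X$ and an abelian scheme $\mathcal A$ over $X_1$, with an action of an order of $E$, all defined over $\Qb$. Its rational homology is $V$, and $E$ acts on its holomorphic differentials through $\Phi+\Phi'$. The $\rho$-part of its first cohomology has rank two. The map sending a point of $\HH$ to the Hodge line in this part is an equivariant M\"obius transformation.

We write $P$ also for the image of $\zeta$ in $X_1$, and use $t$ and $w$ as coordinates near it. Left multiplication by $\delta/\bar\delta$ respects the Hodge structure at $\zeta$ and splits $V$ into two $E$-lines. So $\mathcal A_P$ is isogenous to $A\times A'$, with $A$ of type $\Phi$ and $A'$ of type $\Phi'$.

{\bf 2.} Transport the cohomology of the fibres near $P$ to $P$ by the Gauss--Manin connection. The Hodge line in the $\rho$-part is then spanned by $\omega_\rho+Y\omega'_\rho$, with a power series $Y\in t\,\Qb[[t]]$. Over $\C$, $Y$ is a M\"obius coordinate on $\HH$, whose zero and pole are the two fixed points of $\delta$. Therefore $Y$ is a local parameter and $Y\circ\varphi=uY$. This is an identity in $\Qb[[t]]$, so it also holds over $\C_p$. There we have $w\circ\varphi=uw$ as well. Since $u$ is not a root of unity, comparing coefficients gives
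$$
Y=cw,\qquad c\sim\lambda_\tau .
$$

{\bf 3.} Let $g=1+p^kj$ with $k$ large, and let $P_1\in X_1$ be the point near $P$ with coordinate $w=g(0)=p^k\tau(j^2)$. By Lemma \ref{lem:CM} it is algebraic, and $\mathcal A_{P_1}$ has an $E$-linear quasi-endomorphism which does not lie in $E$. For large $k$ the fibres at $P$ and $P_1$ have the same reduction. The resulting identification of their de Rham cohomologies is the parallel transport (\cite{BO}, \cite{Og1}). So the vector $\omega_\rho+Y(P_1)\omega'_\rho$ is an eigenvector of a non-scalar element of
$$
\End^0_E(\bar A\times\bar A')\cong M_2(E).
$$
By Lemma \ref{lem:J} this algebra is generated over $E$ by the two projections, $f$ and $f^{-1}$. It therefore acts by matrices over $\Qb$ in the basis $f^*\omega'_\rho=Q(\Phi,\Phi',\rho)\,\omega_\rho$, $\omega'_\rho$. The eigenlines of a non-scalar $2\times2$ matrix over $\Qb$ are defined over $\Qb$. Hence $Q(\Phi,\Phi',\rho)Y(P_1)$ is algebraic. As $Y(P_1)=cp^k\tau(j^2)$, the claim follows.\qd

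\nn{\bf Corollary.}\label{cor:avg} \emph{One has $\ 2^{-d}\sum_\Phi\log P(\Phi)\equiv\sum_\tau\log\lambda_\tau$.}

\pf Apply Theorem A to $(\Phi,\Phi',\rho)$ and to $(\Phi',\Phi,\bar\rho)$. Lemma \ref{lem:PQ} gives $P(\Phi,\rho)P(\Phi',\bar\rho)\sim\lambda_\tau^2$. For each $\tau$ the CM types fall into $2^{d-1}$ such pairs. So $\prod_\Phi P(\Phi)\sim\prod_\tau\lambda_\tau^{2^d}$.\qd

\section{Some results on the $p$-adic Green function}

\head{Negligible sequences}

A polynomial in $Z$ acts on sequences $(c_m)_{m\ge0}$ through the shift $(Zc)_m=c_{m+1}$.

\nn{\bf Definition.} A sequence in a $\Q$-vector space is \emph{negligible} if it is killed by a non-zero polynomial in $\Q[Z]$ which has at most a simple root at $Z=1$.

\nn{\bf Lemma.}\label{lem:negl} (i) \emph{Negligible sequences form a $\Q$-vector space. The sequence $((m+1)v)_m$ is negligible only if $v=0$.}

(ii) \emph{Let $T$ be an endomorphism of an abelian group, killed by a polynomial $\mu\in\Z[Z]$ without multiple roots. Let $\ell>1$ be an integer, and suppose that $Tc_m=c_{m+1}+\ell c_{m-1}$ for $m\ge1$. Then $\Pi(Z)=Z^{\deg\mu}\mu(Z+\ell/Z)$ kills $(c_m)$, and $\Pi$ has at most a simple root at $1$.}

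\pf (i) For the first claim take least common multiples. For the second we may assume $\Pi(1)=0$ and $\Pi'(1)\neq0$. Then $\Pi$ maps the sequence to the constant sequence $\Pi'(1)v$.

(ii) We have $(Z^2+\ell)c=ZTc$, so $\Pi c=Z^{\deg\mu}\mu(T)c=0$. The derivative of $Z+\ell/Z$ at $1$ is $1-\ell\ne0$.\qd

\nn{\bf Definition.} Let $\fm$ be a positive integer. An element $\varpi\in O_F$ is \emph{$\fm$-admissible} if it generates a prime ideal $\q$ which splits in $E$, and $\varpi=\xi\bar\xi$ with $\xi\in O_E$, $\xi\equiv1\bmod\fm$. We write $\ell$ for the absolute norm of $\q$.

Such elements exist, because the trivial ray class of $E$ modulo $\fm$ contains infinitely many primes of degree one.

\head{Definition of the Green function}

We keep the notation of section 2, and now assume also that $B$ is ramified at all primes in $S$ other than $\p$. For $\gamma=x+yj$ with $xy\ne0$ put $R(\gamma)=j^2N(y)/N(x)$. Then
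$$
\tau R(\gamma)=\gamma(0)/\gamma(\infty)
$$
is the cross ratio of the four points $0,\infty,\gamma(0),\gamma(\infty)$. Let
$$
M=\{\gamma\in B:\ \gamma\in M_v\text{ for all finite }v\notin S\},
$$
where $M_v\subset B_v$ is compact and open, and is the completion of a fixed order for almost all $v$. We assume $M\cap Ej=\emptyset$. Choose $K$ with $K_vM_v=M_v$ for $v\notin S$. The elements of $M$ of given norm $n\neq0$ lie in a compact subset of the finite ad\`eles of $B$ away from $\p$. So they form finitely many $\Gamma$-orbits.

Let $\cS\subset B^\times$ be a finite union of $\Gamma$-orbits, and fix a point $w_0\in\HH_\p$ outside the orbit $B^\times(0)$. The theta function
$$
\Theta_\cS(w)=\prod_{\gamma\in\cS}\frac{(w-\gamma(0))\,(w_0-\gamma(\infty))}{(w-\gamma(\infty))\,(w_0-\gamma(0))}
$$
converges in any order to a meromorphic function on $\HH_\p$ \cite[Chapter II]{GP}. The factor of an element of $E$ is $w/w_0$. Up to constants, $\Theta_\cS$ does not depend on $w_0$, and $\Theta_{g\cS}(w)=\Theta_\cS(g^{-1}w)$. In particular $\Theta_\cS$ is $\Gamma$-invariant up to a character of $\Gamma$.

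\nn{\bf Definition.} For $n\in F^\times$ we put
$$
e(M,n)=\#\{\gamma\in M\cap E:\Nrd\gamma=n\},\qquad
G(M,n)=\sum_{\substack{\gamma\in M\setminus E\\ \Nrd\gamma=n}}\log\tau R(\gamma).
$$
Let $\Theta$ be the theta function of the set of elements of norm $n$ in $M$, and write $\Theta=w^{e(M,n)}\Theta^*$. Then $\Theta^*$ is finite and non-zero at $0$ and $\infty$. The series converges, and
\begin{equation}\label{eq:GTheta}
G(M,n)=\log\big(\Theta^*(0)/\Theta^*(\infty)\big).
\end{equation}

\head{The Green function at a CM point}

Fix $n_0\in F^\times$. Outside a finite set of places $v$, the elements $n_0$ and $j^2$ are units, $M_v=O_{E,v}\oplus O_{E,v}j\cong M_2(O_v)$ and $K_v=M_v^\times$. Choose $\fm$ divisible by $p$ and by the exceptional places. Choose it so highly divisible that $\xi\equiv1\bmod\fm$ implies $\xi,\bar\xi\in K_v$ at the exceptional places $v\ne\p$ and at $v\in S\setminus\{\p\}$. Let $\varpi$ be $\fm$-admissible and put
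$$
\cS_m=\{\gamma\in M:\Nrd\gamma=n_0\varpi^m\},\qquad\Theta_m=\Theta_{\cS_m}.
$$

\nn{\bf Lemma.}\label{lem:hecke} \emph{There is a non-zero $\Pi=\sum\Pi_iZ^i\in\Z[Z]$, with at most a simple root at $1$, such that $\prod_i\Theta_{m+i}^{\Pi_i}$ is $\Gamma$-invariant for every $m\ge0$.}

\pf Let $\mathcal T$ be the set of $g\in B$ of norm $\varpi$ which are integral at $\q$ and lie in $K_v$ for $v\ne\p,\q$. It contains $\xi$ and is stable under conjugation $g\mapsto\bar g=\varpi g^{-1}$. By strong approximation, $g\mapsto gO_\q^2$ is a bijection from $\mathcal T/\Gamma$ to the set of the $\ell+1$ sublattices of index $\ell$ in $O_\q^2$. Let $g_0,\dots,g_\ell$ be representatives.

A primitive matrix with non-unit determinant maps $O_\q^2$ into exactly one of these sublattices. A matrix divisible by $\varpi$ maps it into all of them. Counting with multiplicities, we get for $m\geq1$
$$
\sum_ig_i\cS_m=\cS_{m+1}+\ell\cdot\varpi\cS_{m-1}.
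$$
Let $\mathcal K$ be the group of non-zero meromorphic functions on $\HH_\p$. The classes of the $\Theta_m$ lie in $H^0(\Gamma,\mathcal K/\C_p^\times)$. Their characters $c_m$ are their images under the connecting map to
$$
H^1(\Gamma,\C_p^\times)=H^1(\Gamma,\Z)\otimes\C_p^\times .
$$
The Hecke operator $T$ defined by $\mathcal T$ commutes with this map. Hence, written additively, $Tc_m=c_{m+1}+\ell c_{m-1}$.

The space $H^1(\Gamma,\mathbb R)$ is the space of $\Gamma$-invariant harmonic cochains on the tree of $\mathrm{PGL}_2(F_\p)$. Since $\mathcal T^{-1}=\varpi^{-1}\mathcal T$, the operator $T$ is self-adjoint for the standard inner product on it. So its minimal polynomial on $H^1(\Gamma,\Z)$ has no multiple roots, and Lemma \ref{lem:negl}(ii) applies.\qd

\nn{\bf Theorem B.}\label{thm:B} \emph{For every $\fm$-admissible $\varpi$, the sequence}
$$
m\longmapsto G(M,n_0\varpi^m)-2\,e(M,n_0\varpi^m)\log\lambda_\tau
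$$
\emph{is negligible in $\C_p/\LL$.}

\pf Fix $m$, and put $\Theta=\prod_i\Theta_{m+i}^{\Pi_i}$ and $k=\sum_i\Pi_i\,e(M,n_0\varpi^{m+i})$. By Lemma \ref{lem:hecke}, $\Theta$ is a rational function on $X$ over $\C_p$. Its divisor is supported on images of points $g(0)$, since $\infty=j(0)$. These are algebraic by Lemma \ref{lem:CM}. So $\Theta=c\,\Psi$, with $c\in\C_p^\times$ and $\Psi\in\Qb(X)$.

Write $\Theta=w^k\Theta^*$. The function $\Psi$ has order $k$ at the image of $0$ and order $-k$ at the image of $\infty$. Its leading coefficients with respect to algebraic local parameters are algebraic. By \ref{def:lambda},
$$
\Theta^*(0)\sim c\,\lambda_\tau^{k},\qquad\Theta^*(\infty)\sim c\,\lambda_\tau^{-k}.
$$
Now \eqref{eq:GTheta} gives $\sum_i\Pi_i\,G(M,n_0\varpi^{m+i})\equiv2k\log\lambda_\tau$. So $\Pi$ kills the sequence.\qd

\section{Generating series and the derivative of $L_p$}

Let $\mathfrak f$ be the conductor of $\eta$. Choose a prime $\fr\notin S$ which is inert in $E$. Let $\Sigma$ consist of $S$, $\fr$ and the primes dividing $\mathfrak f$. No prime in $\Sigma$ splits. For a character $\chi$ of the ideals prime to $\Sigma$ and a totally positive $\nu\in O_F[1/p]$ we put
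$$
b_\chi(\nu)=\sum_{\mathfrak a\mid\nu,\ (\mathfrak a,\Sigma)=1}\chi(\mathfrak a),\qquad
a_\chi(\nu)=\begin{cases}b_\chi(\nu)&\text{if }\fr\nmid\nu,\\0&\text{if }\fr\mid\nu.\end{cases}
$$
These numbers do not change when $\nu$ is multiplied by $p$. We abbreviate $a=a_\eta$, $b=b_\eta$ and
$$
c_0=2^{-d}L^\Sigma(0,\eta)=2^{1-d}L_p(0)\in\Q^\times ,
$$
where $L^\Sigma$ is the $L$-function without the Euler factors at $\Sigma$.

Let $\langle\,\cdot\,\rangle:\Q_p^\times\to1+2p\Z_p$ be the projection which kills $p$ and the roots of unity. A continuous character $\theta:1+2p\Z_p\to\C_p^\times$ gives an id\`ele class character $\psi$ of $F$, trivial at infinity, with
$$
\psi(\mathfrak a)=\theta\langle N_{F/\Q}\mathfrak a\rangle^{-1}\quad\text{for }\mathfrak a\text{ prime to }p,\qquad
\psi_\p(y)=\theta\langle N_{F_\p/\Q_p}y\rangle\quad\text{for }\p\in S .
$$
We put $\chi=\eta\psi$, and view the Iwasawa algebra $\Lambda=\Z_p[[1+2p\Z_p]]$ as a ring of functions of $\theta$. We shall use the following result of Deligne and Ribet \cite{DR}. There is an element $L^\Sigma(\theta)$ of the fraction field of $\Lambda$, regular at the characters of finite order, where it takes the values $L^\Sigma(0,\chi)$. At $\theta(x)=x^s$ it equals $L_p(s)\,(1+\langle N_{F/\Q}\fr\rangle^{-s})$.

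\nn{\bf Definition.} For a totally positive $n\in O_F$ we put
\begin{equation}\label{eq:C}
C(n,\theta)=2^{-d}L^\Sigma(\theta)\,a_{\chi^{-1}}(n)+\sum_{\nu+\nu'=n}a_{\chi^{-1}}(\nu)\,b_\chi(\nu')\prod_{\p\in S}\big(1-\chi_\p(-\nu'/\nu)\big),
\end{equation}
where $\nu$ and $\nu'$ run over totally positive elements of $O_F[1/p]$. We write $C'(n)$ for the derivative of $C(n,x^s)$ at $s=0$.

Only finitely many $\nu$ have a given denominator, and $-\nu'/\nu=1-n/\nu$ tends to $1$ at $\p$ when the denominator grows at $\p$. So the sum converges in $\Lambda$ and may be differentiated term by term. For $\theta$ of finite order it is a finite sum.

Let $\mathcal M$ be the space of Hilbert modular forms of parallel weight $2$ on $\Gamma_0(p\mathfrak f\fr^3)$ with coefficients in $\Qb$ (see the appendix).

\nn{\bf Proposition.}\label{prop:finite} \emph{If $\theta$ has sufficiently large finite order, then $\sum_{n\gg0}C(n,\theta)q^n\in\mathcal M$.}

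\pf For such $\theta$ we have $\psi_v^2\ne1$, and hence $\chi_v\ne1$, for every $v\in\Sigma$. So the Eisenstein series $G_\chi^I$ and $G^I_{\chi^{-1}}$ of Proposition \ref{prop:eis} exist for all $I\subset S$. They have level $p^{k_0}\mathfrak f\fr$ for some $k_0\geq1$, and their characters are inverse to each other. Let $\flat$ remove the terms whose index is divisible by $\fr$, including the constant term. By \ref{ops}(i),
$$
H=\sum_{I\subset S}(-1)^{|I|}\chi_I(-1)\,\big(G^I_{\chi^{-1}}\big)^\flat\,G^I_\chi
$$
is a form of weight $2$ on $\Gamma_0(p^{k_0}\mathfrak f\fr^3)$, with trivial character and without constant term. By \ref{ops}(ii), $U_p^kH\in\mathcal M$ for $k\ge k_0$.

We compute the coefficient of $q^{np^k}$ in $H$. The constant term of $G_\chi^I$ contributes only for $I=\emptyset$, and gives the first term of \eqref{eq:C}. In the other terms the sum over $I$ gives the product over $S$. After dividing the indices by $p^k$ we obtain \eqref{eq:C}, with the sum restricted to $\nu\in p^{-k}O_F$. For large $k$ this restriction removes only terms which vanish. Thus the coefficients of $U_p^kH$ converge one by one to the $C(n,\theta)$, each being eventually constant. As $\mathcal M$ has finite dimension, the limit lies in $\mathcal M$.\qd

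\nn{\bf Theorem C.}\label{thm:C} \emph{The series $\sum_{n\gg0}C'(n)q^n$ lies in $\mathcal M\otimes_{\Qb}\C_p$.}

\pf Consider a finite $\Qb$-linear combination of Fourier coefficients which vanishes on $\mathcal M$. By Proposition \ref{prop:finite}, the corresponding combination of the $C(n,\theta)$ vanishes for infinitely many $\theta$. It vanishes identically by the Weierstrass preparation theorem. Hence it also vanishes for the $C'(n)$. These linear conditions cut out $\mathcal M\otimes\C_p$.\qd

\nn{\bf Corollary.}\label{cor:Cnegl} \emph{If $p\mathfrak f\fr^3$ divides $\fm$ and $\varpi$ is $\fm$-admissible, then $m\mapsto C'(\varpi^m)$ is negligible.}

\pf Let $c_m$ be the linear form on $\mathcal M$ given by the coefficient of index $\varpi^m$. By \ref{ops}(iii), Lemma \ref{lem:negl}(ii) applies to $(c_m)$.\qd

For a pair $(\nu,\nu')$ as in \eqref{eq:C} we put $\varepsilon_\p=\eta_\p(-\nu'/\nu)=\pm1$. Let $\tau$ induce $\p$. We call the pair \emph{of type $\tau$} if $\varepsilon_\p=1$ and $\varepsilon_{\p'}=-1$ for all other $\p'\in S$. We define
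$$
g_\tau(n)=\sum_{\substack{\nu+\nu'=n\\ \text{of type }\tau}}a(\nu)\,b(\nu')\,\log\tau(\nu'/\nu).
$$
This converges. Indeed $\varepsilon_{\p'}=-1$ bounds the denominator of $\nu$ at $\p'$, and $\nu'/\nu$ tends to $-1$ at $\p$.

\nn{\bf Proposition.}\label{prop:der} \emph{One has}
$$
C'(n)\equiv c_0\,a(n)\,\frac{L_p'(0)}{L_p(0)}-2^{r-1}\sum_\tau g_\tau(n).
$$

\pf The logarithmic derivative of each value of $\psi$ or $\psi_\p$ occurring in \eqref{eq:C} is the logarithm of an algebraic number. So the first term of \eqref{eq:C} contributes $c_0a(n)L_p'(0)/L_p(0)$ modulo $\LL$.

In the sum, the factor at $\p$ is $1-\varepsilon_\p\langle N_{F_\p/\Q_p}(\nu'/\nu)\rangle^s$. At $s=0$ it equals $2$ if $\varepsilon_\p=-1$, and $0$ if $\varepsilon_\p=1$. There are only finitely many terms with all $\varepsilon_\p=-1$, so their total derivative lies in $\LL$. A term with two or more signs $+1$ has derivative zero. A term whose only sign $+1$ is at $\p$ has derivative
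$$
-2^{r-1}a(\nu)\,b(\nu')\log N_{F_\p/\Q_p}(\nu'/\nu).
$$
Finally, $\log N_{F_\p/\Q_p}$ is the sum of $\log\tau$ over the embeddings $\tau$ inducing $\p$.\qd

\section{Comparison of the two series}

We first write $g_\tau$ in terms of Green functions.

\nn{\bf Lemma.}\label{lem:unfold} \emph{For each $\tau$ there are finitely many triples $(B_i,M_i,\kappa_i)$, with $B_i,M_i$ as in section 3 and $\kappa_i\in F^\times$, such that for all totally positive $n\in O_F$}
$$
g_\tau(n)=w_E^{-2}\sum_iG(M_i,n/\kappa_i),\qquad
2^{-r}c_0\,a(n)=w_E^{-2}\sum_ie(M_i,n/\kappa_i).
$$
\emph{Here $w_E$ is the number of roots of unity in $E$.}

\pf We use the pairs $(\kappa,\fc)$ of Proposition \ref{prop:theta}. Let $i$ run over the couples $(\kappa,\fc)$, $(\kappa',\fc')$ for which $\eta_\p(-\kappa'/\kappa)=1$ and $\eta_{\p'}(-\kappa'/\kappa)=-1$ for all other $\p'\in S$. Put $\kappa_i=\kappa$ and
$$
B_i=E\oplus Ej\ \text{ with }j^2=-\kappa'/\kappa,\qquad
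M_i=\{x+yj:\ x\in\fc[1/p],\ y\in\fc'[1/p],\ \fr\nmid\kappa N(x)\}.
$$
Then $B_i$ is totally definite, split at $\p$ and ramified at the other primes in $S$. Also $M_i\cap Ej=\emptyset$. For $\gamma=x+yj$ put $\nu=\kappa N(x)$ and $\nu'=\kappa'N(y)$. We have $\Nrd\gamma=(\nu+\nu')/\kappa$ and $R(\gamma)=-\nu'/\nu$. The first identity now follows from \eqref{eq:theta}, applied to $p^{2k}\nu$ and $p^{2k}\nu'$ with $k$ large.

For given $\kappa$, the classes $\kappa'$ are restricted by $r$ sign conditions. These are independent, because $\Sigma$ is larger than $S$. By Proposition \ref{prop:theta} the number of permitted pairs $(\kappa',\fc')$ is therefore $2^{-r}c_0w_E$. Summing the elements with $y=0$ over $(\kappa,\fc)$, and using \eqref{eq:theta} again, gives the second identity.\qd

\nn{\bf Main Theorem.} \emph{If no prime of $F$ above $p$ splits in $E$, then}
$$
2^{-d}\sum_\Phi\log P(\Phi)\ \equiv\ \sum_\tau\log\lambda_\tau\ \equiv\ \frac{L_p'(0)}{L_p(0)} .
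$$

\pf The first congruence is Corollary \ref{cor:avg}. For the second, choose $\fm$ so that Corollary \ref{cor:Cnegl} applies, and so that Theorem B applies to all the finitely many $M_i$ and $n_0=1/\kappa_i$, for all $\tau$. Let $\varpi$ be $\fm$-admissible. As $\q$ splits in $E$, we have $a(\varpi^m)=m+1$.

By Theorem A, $\lambda_\tau$ is the same for all the algebras $B_i$. So Theorem B and Lemma \ref{lem:unfold} show that
\begin{equation}\label{eq:single}
g_\tau(\varpi^m)-2^{1-r}c_0\,(m+1)\log\lambda_\tau
\end{equation}
is negligible in $\C_p/\LL$. By Corollary \ref{cor:Cnegl} and Proposition \ref{prop:der}, so is
$$
c_0\,(m+1)\frac{L_p'(0)}{L_p(0)}-2^{r-1}\sum_\tau g_\tau(\varpi^m).
$$
Hence
$$
(m+1)\,c_0\Big(\frac{L_p'(0)}{L_p(0)}-\sum_\tau\log\lambda_\tau\Big)
$$
is negligible in $\C_p/\LL$. Since $c_0\in\Q^\times$, Lemma \ref{lem:negl}(i) finishes the proof.\qd

\nn{\bf Remark.} Let $E$ be imaginary quadratic of discriminant $-D$ and class number $h$, and let $p$ be odd and inert. Then $L_p(0)=4h/w_E$. With the formula of Ferrero and Greenberg \cite{FG} for $L_p'(0)$, the theorem becomes
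$$
\log\int\alpha\wedge J^*\alpha\ \equiv\ \frac{w_E}{4h}\sum_{0<k<D}\eta(k)\log\Gamma_p(k/D).
$$
This is the formula of Ogus \cite{Og2}, up to an algebraic factor.

\nn{\bf Remark.} Suppose that the Galois group permutes the CM types of $E$ transitively, as it does for every non-Galois quartic CM field. The left hand side of the Main Theorem is then the average over the conjugates of a single abelian variety. So in this case we obtain the $p$-adic analogue of Colmez's conjecture itself, modulo $\LL$.

\nn{\bf Remark.} The proof also computes each period $\lambda_\tau$ separately. If $\Pi=\sum\Pi_mZ^m$ kills \eqref{eq:single} and has a simple root at $1$, then
$$
\log\lambda_\tau\equiv\frac{2^{r-1}}{c_0\,\Pi'(1)}\sum_m\Pi_m\,g_\tau(\varpi^m).
$$

\appendix
\section{Appendix: Hilbert modular forms of weight one and two}

Everything here is classical. Let $\fd$ be the different of $F$ and
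$$
\Gamma_0(\fn)=\Big\{\begin{pmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{pmatrix}\in\mathrm{SL}_2(F):\ g_{11},g_{22}\in O_F,\ g_{12}\in\fd^{-1},\ g_{21}\in\fn\fd\Big\}.
$$
Forms on this group have expansions in $q^\nu=\exp(2\pi i\operatorname{tr}\nu z)$, where $\nu\in O_F$ is zero or totally positive. The forms of given weight make up a space of finite dimension, which has a basis with algebraic coefficients \cite{Sh2}. For a set $I$ of finite places we write $\chi_I=\prod_{v\in I}\chi_v$.

\head{Eisenstein series}

\nn{\bf Proposition.}\label{prop:eis} \emph{Let $\chi$ be a totally odd Hecke character of finite order, unramified outside $\Sigma$, with $\chi_v\ne1$ for all $v\in\Sigma$. Let $\fn$ be divisible by the conductor of $\chi$ and by all primes in $\Sigma$. For $I\subsetneq\Sigma$, the series}
$$
G^I_\chi=c_I+\sum_{0\ll\nu\in O_F}\chi_I(\nu)\,b_\chi(\nu)\,q^\nu,\qquad
c_I=\begin{cases}2^{-d}L^\Sigma(0,\chi)&\text{if }I=\emptyset,\\0&\text{if }I\neq\emptyset,\end{cases}
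$$
\emph{is a form of weight one on $\Gamma_0(\fn)$. Its character is inverse to that of $G^I_{\chi^{-1}}$.}

\pf For $I=\emptyset$ this is the usual Eisenstein series of weight one, stabilized at $\Sigma$; see \cite[\S6]{DR} or \cite[Proposition 2.1]{DDP}. It generates the automorphic representation $\bigotimes\pi(1,\chi_v)$.

Let $v\in\Sigma$. Since $\chi_v\neq1$, the Kirillov model of $\pi(1,\chi_v)$ consists of the locally constant functions on $F_v^\times$ which vanish for large $|y|$ and equal $|y|^{1/2}(c+c'\chi_v(y))$ near $0$. The pair $(c,c')$ is the image of the function in the Jacquet module \cite[\S3]{JL}.

The function $|y|^{1/2}1_{O_v}(y)$ is the new vector if $\chi_v$ is ramified, and a stabilized spherical vector otherwise. The local group $\Gamma_0(\fn)$ acts on it by $\chi_v(g_{22})$. Now $\pi(1,\chi_v)=\pi(1,\chi_v^{-1})\otimes\chi_v$. Hence the same group acts on $|y|^{1/2}\chi_v(y)1_{O_v}(y)$ by $\chi_v(g_{11})$. Take the second function for $v\in I$, the first for $v\in\Sigma\setminus I$, and the spherical vector elsewhere. This gives a form with the stated non-constant coefficients. Its character is inverted when $\chi$ is inverted.

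The constant term of a vector in this representation, evaluated at $\mathrm{diag}(y,1)$, has the form $|y|^{1/2}(c+c'\chi(y))$ for id\`eles $y$. It factors through each local Jacquet module. So a place in $I$ forces $c=0$, and a place in $\Sigma\setminus I$ forces $c'=0$.\qd

\head{Binary theta series}

Let $\kappa$ run over representatives of the totally positive classes in $F^\times/N(E^\times)$ with $\eta_v(\kappa)=1$ for all $v\notin\Sigma$. By Hasse's norm theorem and reciprocity, $\kappa\mapsto(\eta_v(\kappa))_{v\in\Sigma}$ identifies these classes with the systems of signs whose product is $1$. For each $\kappa$, consider the fractional ideals $\fc$ of $E$ which are maximal subject to $\kappa N(\fc)\subset O_F$. Let $\fc$ run over representatives for their orbits under the group $E^1$ of elements of norm one.

\nn{\bf Proposition.}\label{prop:theta} \emph{The number of ideals $\fc$ is finite and is the same for each $\kappa$. The total number of pairs $(\kappa,\fc)$ is $c_0w_E$. For totally positive $\nu\in O_F$ one has}
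\begin{equation}\label{eq:theta}
b(\nu)=w_E^{-1}\sum_{(\kappa,\fc)}\#\{x\in\fc:\ \kappa N(x)=\nu\}.
\end{equation}

\pf For given $\kappa$, the group of ideals of norm one acts simply transitively on the maximal ideals $\fc$ just described. This group is finite modulo $E^1$, which gives the first claim.

If $\nu$ lies in none of the classes $\kappa$, it has odd order at some inert prime outside $\Sigma$, and both sides of \eqref{eq:theta} vanish. Otherwise write $\nu=\kappa N(x_1)$. The number of all maximal $\fc$ containing $x_1$ is the product of $\operatorname{ord}_v(\nu)+1$ over the split primes $v$, and this is $b(\nu)$. The group $E^1$ acts simply transitively on the solutions of $\kappa N(x)=\nu$, and the stabilizer of each $\fc$ has order $w_E$. This proves \eqref{eq:theta}.

So $G^\emptyset_\eta$ and $w_E^{-1}\sum_{(\kappa,\fc)}\sum_{x\in\fc}q^{\kappa N(x)}$ are forms of weight one, on some congruence subgroup, which differ by a constant. That constant is zero. Comparing constant terms gives the number of pairs.\qd

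\head{Three operators}

\nn{\bf Remark.}\label{ops} Let $f=\sum c(\nu)q^\nu$ be a form on $\Gamma_0(\fn)$.

(i) The series $f^\flat=\sum_{\fr\nmid\nu}c(\nu)q^\nu$ is a form on $\Gamma_0(\fn\fr^2)$ with the same character. It is $f$ minus the average of the translates of $f$ by $\fr^{-1}\fd^{-1}/\fd^{-1}$.

(ii) Let the character be trivial and $p\mid\fn$. Then $U_pf=\sum c(p\nu)q^\nu$ is a form on $\Gamma_0(\fn)$. If $p^2\mid\fn$, it is a form on $\Gamma_0(\fn/p)$, because it is a multiple of the trace of $f(z/p)$ to that group.

(iii) Let the weight be $2$ and the character trivial. Let $\varpi\equiv1\bmod\fn$ be a totally positive prime element of norm $\ell$. The Hecke operator $T_\varpi$ replaces $c(\nu)$ by $c(\varpi\nu)+\ell\,c(\nu/\varpi)$. It is self-adjoint for the Petersson product, which splits off the cusp forms, and it multiplies the constant terms at all cusps by $\ell+1$. So it is diagonalizable. Its eigenvalues are algebraic, and hence it is killed by a polynomial in $\Z[Z]$ without multiple roots.

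\end{document}
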